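\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}_+}
\newcommand{\Leb}{\mathscr{L}^6}
\newcommand{\Com}{\mathscr{C}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\eeta}{\boldsymbol{\eta}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\fr}{\hfill$\blacksquare$}
\DeclareMathOperator{\dive}{div}
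\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Renormalized solutions and Lagrangian flows\\ for the relativistic Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the chain rule for bounded weak solutions to the relativistic Vlasov equation driven by any finite energy solution of Maxwell's equations with sources in $L\log L$. No differentiability of the field is assumed. The main step is a commutator estimate for the heat semigroups of a family of Dirichlet forms on phase space, built from the field itself.

It follows that every bounded finite energy weak solution of the relativistic Vlasov--Maxwell system is renormalized, is transported by a unique measure preserving flow, and conserves all Casimir functionals. We also obtain global renormalized solutions, without defect measures, to the relativistic Vlasov--Maxwell--Boltzmann system with bounded total cross section and large initial data.
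\end{abstract}

\tableofcontents

\section{Introduction}

The relativistic Vlasov--Maxwell system describes a plasma by a density $f(t,x,p)\ge0$ on $\R^3\times\R^3$ and an electromagnetic field $F=(E,B)$. With $\jp p=\sqrt{1+|p|^2}$ and $v(p)=p/\jp p$, it reads
\begin{gather}
\partial_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_pf=0,\label{eq:vlasov}\\
\partial_tE=\curl B-j,\qquad \partial_tB=-\curl E,\qquad \dive E=\rho,\qquad\dive B=0,\label{eq:maxwell}\\
\rho=\int f\,dp,\qquad j=\int vf\,dp.\label{eq:sources}
\end{gather}
Global weak solutions for large data were constructed by DiPerna and Lions \cite{DL-VM} in 1989; see \cite{Rein} for the relativistic system with bounded $f$. In the same year DiPerna and Lions introduced renormalized solutions and flows for Sobolev vector fields \cite{DL-ODE}, a theory later extended to $BV$ coefficients in \cite{Bouchut,Ambrosio}. The second theory does not apply to the solutions given by the first, since the energy only bounds $F$ in $L^2$. It has remained open whether a weak solution is \emph{renormalized}, meaning that $\beta(f)$ solves \eqref{eq:vlasov} whenever $f$ does. The same goes for the conservation of the Casimir functionals $\int\beta(f)$ and for the existence of a flow of particles. We refer to \cite{BBN} for a discussion of the problem.

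We answer these questions. Our main result, Theorem~\ref{thm:chain}, is the chain rule for bounded weak solutions to \eqref{eq:vlasov}, with an integrable right hand side allowed, whenever $F$ has finite energy and its sources are in $L\log L$. It has the following consequences.
\begin{itemize}
\item[(i)] Every bounded finite energy weak solution to \eqref{eq:vlasov}--\eqref{eq:sources} is renormalized and strongly continuous in time. It is transported by a unique measure preserving flow of the Lorentz equations and conserves all Casimir functionals (Theorem~\ref{thm:VM}).
\item[(ii)] If a relativistic Boltzmann operator with bounded total cross section is added to \eqref{eq:vlasov}, the system has a global renormalized solution for all data with finite mass, energy, entropy and first moment in $x$ (Theorem~\ref{thm:VMB}).
\end{itemize}

To our knowledge, earlier results in the direction of (i) either assume more regularity or change the system. Bardos, Besse and Nguyen \cite{BBN} prove renormalization when both $f$ and $F$ have enough fractional derivatives. Champagnat and Jabin \cite{CJ} construct flows for bounded forces in $H^{3/4}$. The Lagrangian structure of the Vlasov--Poisson system is established in \cite{ACF,BBC}, and that of quasi-static approximations of \eqref{eq:maxwell} in \cite{BM}; in these models the field is one derivative smoother than its sources. The closest result is due to Jabin and Masmoudi \cite{JM}. They construct the flow for fields in the energy space which solve Maxwell's equations \emph{in vacuum}, so that the field is not coupled to the particles.

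As for (ii), renormalized solutions are known for the Boltzmann equation \cite{DL-B}, for its relativistic version \cite{DE} and for the Vlasov--Poisson--Boltzmann system \cite{Lions}. With Maxwell's equations, the missing chain rule has been the obstruction: see \cite{Lions} and \cite{ASR}, where measure valued solutions of the non-relativistic system are used as a substitute. The relativistic system has global solutions close to equilibrium \cite{GuoStrain}.

\smallskip
Our starting point is the commutator estimate of Ambrosio and Trevisan \cite{AT}. They regularize a solution by the heat semigroup $\mathsf P$ of a Dirichlet form. Interpolating along the semigroup, they show that for a divergence free field $\bb$ the commutator, tested against $\vphi$, is a constant multiple of
\[
\int_0^\alpha\!\!\int D^{sym}\bb\,(\mathsf P_su,\mathsf P_{\alpha-s}\vphi)\,ds .
\]
Thus only the \emph{deformation} $D^{sym}\bb$, that is, the Lie derivative of the metric along $\bb$, has to be integrable. In \cite{AT} the metric is given. Here we choose it, in such a way that the Lorentz field has integrable deformation.

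The argument falls into an Eulerian part, a Lagrangian part and the applications, which we now describe in turn.

\smallskip\noindent
{\bf Part 1.} Section~\ref{sec:setup} fixes the notation. Write $K=E+v\times B$ and $\cD=\partial_t+v\cdot\nabla_x$, and consider on phase space the metric $|dx|^2+|\vartheta|^2$, where $\vartheta=dp-S\,dx$ and $S(t,x,p)$ is a matrix. Formally, the Lie derivative of $\vartheta$ along $\cD+K\cdot\nabla_p$ is
\begin{equation}\label{eq:formal}
(\nabla_xK-\cD S)\,dx-(K\cdot\nabla_pS)\,dx+(\nabla_pK-S\,\nabla v)(\vartheta+S\,dx).
\end{equation}
All terms but the first are at most quadratic in $(F,S)$, hence locally integrable if $S$ and $\nabla_pS$ are in $L^2$. In Section~\ref{sec:decomposition} we show that Maxwell's equations give
\[
K=\cD A+R,\qquad \nabla_xA\in L^2_\loc,\qquad\nabla_xR\in L^1_\loc,
\]
so that the choice $S=\nabla_xA$ takes care of the first term too. The reason is that particles are slower than light. This non-resonance goes back to Glassey and Strauss \cite{GS}, and it is also the basis of \cite{BGP} and \cite{JM}.

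The resulting metric is unbounded and only measurable, so the gradient estimates assumed in \cite{AT} are not at hand. In Section~\ref{sec:commutator} we freeze the momentum in $A$. The Dirichlet form then becomes the image of the Euclidean one under a shear, its heat kernel is explicit, and we can compute the commutator on the kernel instead of interpolating. Kernels adapted to the vector field were used, in a different way, in \cite{Bouchut,Ambrosio}.

\smallskip\noindent
{\bf Part 2.} In Section~\ref{sec:flows} we pass from the chain rule to flows. We follow the scheme of \cite{Ambrosio,AT}: solutions are lifted to measures on curves by the superposition principle, and uniqueness for the PDE rules out branching. The energy bound prevents particles from reaching infinite momentum, as in \cite{ACF}.

\smallskip\noindent
{\bf Part 3.} Section~\ref{sec:applications} contains the proofs of (i) and (ii). For (ii) we use the double renormalization argument of Lions \cite{Lions}, which Theorem~\ref{thm:chain} makes available. We do not prove uniqueness or conservation of energy for the nonlinear system. Nor do we treat the non-relativistic system, in which particles may be faster than light.

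\section{Notation and setup}\label{sec:setup}

We write $z=(x,p)\in\R^6$, and $\Leb$ is the Lebesgue measure. The map $v=\nabla\jp p$ is $1$-Lipschitz and $|v|<1$. We fix $T\in(0,\infty)$ and set $I=[0,T)$. For functions of $(t,z)$, the subscript ``loc'' refers to compact subsets of $I\times\R^6$.

\begin{definition}[Admissible fields]\label{def:admissible}
A field $F=(E,B)\in L^\infty(0,T;L^2(\R^3))$ is admissible if it solves \eqref{eq:maxwell} in the sense of distributions, with sources satisfying
\begin{equation}\label{eq:LlogL}
\esssup_{t\in I}\int(|\rho|+|j|)\log(2+|\rho|+|j|)\,dx<\infty .
\end{equation}
\end{definition}

We always use the representative of $F$ which is weakly continuous from $I$ to $L^2$. We set
\[
K=E+v\times B,\qquad \bb=(v,K),\qquad\cT=\partial_t+\bb\cdot\nabla_z=\cD+K\cdot\nabla_p .
\]
Since $v$ is a gradient, $\dive_pK=0$ and $\bb$ is divergence free.

\begin{definition}[Weak solutions]
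Let $g\in L^1_\loc$ and $u_0\in L^1_\loc(\R^6)$. A function $u\in L^2_\loc$ is a weak solution to $\cT u=g$ with datum $u_0$ if
\begin{equation}\label{eq:weak}
\int_0^T\!\!\int(u\,\cT\vphi+g\vphi)\,dz\,dt+\int u_0\,\vphi(0,\cdot)\,dz=0\qquad\forall\vphi\in C^1_c(I\times\R^6).
\end{equation}
\end{definition}

A bounded weak solution has a weakly$^*$ continuous representative $t\mapsto u_t$ on $I$, with value $u_0$ at $t=0$, which we always use. For every $t_0\in I$ it is a weak solution on $[t_0,T)$ with datum $u_{t_0}$.

We shall often use the following consequence of the theorems of Dunford--Pettis and Egorov.

\begin{lemma}[Weak limits of products]\label{lem:product}
On a $\sigma$-finite measure space, let $a_n\to a$ locally in measure with $\sup_n\|a_n\|_\infty<\infty$, and let $c_n\rightharpoonup c$ weakly in $L^1$. Then $a_nc_n\rightharpoonup ac$ weakly in $L^1$.
\end{lemma}

\section{Decomposition of the Lorentz force}\label{sec:decomposition}

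\begin{proposition}\label{prop:decomposition}
Let $F$ be admissible. There exist Borel maps $A,R:I\times\R^6\to\R^3$ such that
\begin{equation}\label{eq:decomposition}
K=\cD A+R
\end{equation}
and the following properties hold, uniformly for $p$ in bounded sets.
\begin{itemize}
\item[(a)] For every $t\in I$, the map $A(t,x,\cdot)$ is smooth for a.e.\ $x$, and for every multi-index $\kappa$
\[
\|\partial_p^\kappa A(t,\cdot,p)\|_{L^6}+\|\nabla_x\partial^\kappa_pA(t,\cdot,p)\|_{L^2}\le C_\kappa\|F(t)\|_{L^2}.
\]
\item[(b)] $R(t,\cdot,p)$ and $\nabla_xR(t,\cdot,p)$ are bounded in $L^1(\R^3)+L^2(\R^3)$, uniformly for a.e.\ $t$.
\item[(c)] $A$ is of class $W^{1,1}$ on bounded subsets of $(0,T)\times\R^6$, with trace $A(0,\cdot,\cdot)$ at $t=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $p$, let $v=v(p)$ and set $L_v=\Delta_x-(v\cdot\nabla_x)^2$. From \eqref{eq:maxwell} and $\curl\curl=\nabla\dive-\Delta$ we get
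\begin{equation}\label{eq:identities}
\begin{aligned}
\cD\big(\curl B-(v\cdot\nabla)E\big)&=L_vE-\nabla\rho+(v\cdot\nabla)j,\\
\cD\big(-\curl E-(v\cdot\nabla)B\big)&=L_vB+\curl j .
\end{aligned}
\end{equation}
Since $|v|<1$, the operator $L_v$ is elliptic, with fundamental solution
\[
N_v(x)=-\frac1{4\pi}\big((1-|v|^2)|x|^2+(v\cdot x)^2\big)^{-1/2}.
\]
Let $L_v^{-1}\partial_i$ denote convolution with $\partial_iN_v$, and define
\begin{align*}
A&=L_v^{-1}\big(\curl B-(v\cdot\nabla)E\big)-v\times L_v^{-1}\big(\curl E+(v\cdot\nabla)B\big),\\
R&=L_v^{-1}\big(\nabla\rho-(v\cdot\nabla)j\big)-v\times L_v^{-1}\curl j .
\end{align*}
The kernels $\partial_p^\kappa\partial_iN_{v(p)}$ are smooth away from $x=0$ and homogeneous of degree $-2$ in $x$, with bounds locally uniform in $p$. The Hardy--Littlewood--Sobolev inequality and Plancherel's theorem give (a). Since $|x|^{-2}\in L^1+L^2$, we also get the bound on $R$ in (b).

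The components of $\nabla_xR$ are Calder\'on--Zygmund transforms of $(\rho,j)$. Such a transform $\mathsf S$ is bounded on $L^2$ and of weak type $(1,1)$. Splitting $h$ at height $\lambda$ to estimate the measure of $\{|\mathsf Sh|>\lambda\}$ gives the classical inequality
\[
\int\min\{|\mathsf Sh|,|\mathsf Sh|^2\}\,dx\le C\int|h|\log(2+|h|)\,dx,
\]
see \cite[Chapters I and II]{Stein}. With \eqref{eq:LlogL}, this completes the proof of (b).

By \eqref{eq:identities}, $L_v(K-\cD A-R)=0$. After integration against a test function of $t$, the distribution $K-\cD A-R$ belongs to $L^1+L^2+L^6$, so it vanishes by Liouville's theorem. This proves \eqref{eq:decomposition}. In particular $\partial_tA=K-R-(v\cdot\nabla_x)A$ is integrable on bounded sets. The weak continuity of $F$ identifies the trace, and (c) follows.
\end{proof}

\section{Renormalization}\label{sec:commutator}

\begin{theorem}[Chain rule]\label{thm:chain}
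Let $F$ be admissible, and let $u$ be a bounded weak solution to $\cT u=g$ with $g\in L^1_\loc$ and datum $u_0$. Then, for every $\beta\in C^1(\R)$, the function $\beta(u)$ is a weak solution to
\[
\cT\beta(u)=\beta'(u)\,g
\]
with datum $\beta(u_0)$.
\end{theorem}

We prove the theorem in Section~\ref{sec:proof}, after introducing the regularization and estimating its commutator with $\cT$.

\subsection{Sheared heat semigroups}

For $t\in I$ and $q\in\R^3$, consider the Dirichlet form
\[
\mathcal E^{t,q}(u)=\int\big|\nabla_xu+\nabla_xA(t,x,q)^{\mathsf T}\nabla_pu\big|^2+|\nabla_pu|^2\,dz,
\]
defined as the pull-back of the Euclidean form by the measure preserving shear $(x,p)\mapsto(x,p-A(t,x,q))$. We spread the mass located at $z=(x,p)$ by the heat semigroup of $\mathcal E^{t,p}$, run for time $\eps^2/2$.

Explicitly, let $\sG$ be the standard Gaussian density on $\R^6$. Given $\eps>0$ and $(y,w)\in\R^6$, define $\Phi(t,z)=z^*=(x^*,p^*)$ by
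\begin{equation}\label{eq:Phi}
x^*=x+\eps y,\qquad p^*=p+\eps w+[A],
\end{equation}
where here and below
\[
[a]:=a(t,x^*,p)-a(t,x,p)
\]
for any function $a$. Note that the momentum in $[a]$ is $p$ in both terms. For fixed $(t,z)$, the map $(y,w)\mapsto z^*$ is one to one and sends $\sG\,dy\,dw$ to $k_\eps(t,z^*,z)\,dz^*$, where
\[
k_\eps(t,z^*,z)=\eps^{-6}\,\sG\Big(\frac{x^*-x}\eps,\frac{p^*-p-[A]}\eps\Big).
\]
For $h\in L^1(\R^6)$ we set
\[
J^t_\eps h(z^*)=\int k_\eps(t,z^*,z)\,h(z)\,dz,
\]
and for functions of $(t,z)$ we write $(J_\eps h)_t=J^t_\eps h_t$. Since $\int k_\eps\,dz^*=1$, these operators are positive contractions of $L^1$.

\begin{lemma}\label{lem:approx}
For every $t\in I$ and $h\in L^1(\R^6)$, $J^t_\eps h\to h$ in $L^1(\R^6)$ as $\eps\downarrow0$. Consequently $J_\eps h\to h$ in $L^1(I\times\R^6)$ for every $h$ in this space.
\end{lemma}

\begin{proof}
By contractivity we may assume $h\in C_c(\R^3\times B_r)$. The measure $J^t_\eps h\,\Leb$ is the average of $\Phi_\#(h\Leb)$ with respect to $\sG\,dy\,dw$. Hence it suffices to prove that $\Phi_\#(h\Leb)\to h\Leb$ in total variation for fixed $(y,w)$.

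The map $\Phi$ acts on the fibre over $x$ by $\phi_x(p)=p+\eps w+[A]$, and then translates $x$ by $\eps y$. By Proposition~\ref{prop:decomposition}(a) and the embedding $H^3(B_r)\subset C^1(\overline B_r)$,
\[
\int\|[A](t,x,\cdot)\|^2_{C^1(\overline B_r)}\,dx\le C\eps^2|y|^2\|F(t)\|_{L^2}^2 .
\]
Thus $\|\phi_x-\mathrm{id}\|_{C^1(\overline B_r)}\to0$ locally in measure, as a function of $x$. When this norm is less than $1/2$, $\phi_x$ is a diffeomorphism of $B_r$ onto its image. The change of variables formula then shows that $\|(\phi_x)_\#h(x,\cdot)-h(x,\cdot)\|_{TV}$ tends to $0$ with the norm. This quantity is always at most $2\|h(x,\cdot)\|_{L^1}$, so its integral in $x$ tends to $0$. We conclude by the continuity of translations in $L^1$.
\end{proof}

\subsection{The commutator lemma}

\begin{lemma}[Commutator estimate]\label{lem:commutator}
Let $u$, $g$, $u_0$ be as in Theorem~\ref{thm:chain}. Assume that $u$ and $g$ vanish outside a compact set $\Sigma\subset I\times\R^6$, and that $u_0$ has compact support. Then $u_\eps=J_\eps u$ is a weak solution to
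\begin{equation}\label{eq:regularized}
\cT u_\eps=J_\eps g+\Com_\eps
\end{equation}
with datum $J_\eps^0u_0$, where $\Com_\eps\rightharpoonup0$ weakly in $L^1(I\times\R^6)$ as $\eps\downarrow0$. Moreover, $u_\eps\in W^{1,1}((0,T)\times\R^6)$ and $|F||\nabla_pu_\eps|\in L^1$.
\end{lemma}

\begin{proof}
\emph{Step 1: a shifted test function.} Identity \eqref{eq:weak} holds for every bounded $\psi$ which is $W^{1,1}$ on bounded subsets of $(0,T)\times\R^6$ and has $\nabla_p\psi\in L^2_\loc$, with $\psi(0,\cdot)$ understood as a trace. To see this, extend $\psi$ evenly in $t$, cut it off away from the supports of $u,g,u_0$ and mollify it. One can pass to the limit because $u,u_0\in L^\infty$, $g\in L^1$ and $K\in L^2_\loc$.

Fix $\vphi\in C^1_c(I\times\R^6)$ and $(y,w)$. By Proposition~\ref{prop:decomposition}, $\psi(t,z)=\vphi(t,\Phi(t,z))$ is such a function. We have $\cT x^*=v(p)$. Also, $\cD$ commutes with translations in $x$, so \eqref{eq:decomposition} gives $\cD[A]=[K]-[R]$. Therefore
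\[
\cT p^*=K(t,x,p)+[K]-[R]+(K\cdot\nabla_p)[A]=K(t,x^*,p)-[R]+(K\cdot\nabla_p)[A],
\]
where $K$ without arguments is evaluated at $(t,x,p)$. The increment of the force in $x$ has cancelled. It follows that
\begin{equation}\label{eq:Tpsi}
\cT\psi=(\cT\vphi)(t,z^*)+\nabla_z\vphi(t,z^*)\cdot V,
\end{equation}
where $V=\cT\Phi-\bb(t,z^*)=(V^x,V^p)$ is given by
\begin{equation}\label{eq:V}
V^x=v(p)-v(p^*),\qquad V^p=V^x\times B(t,x^*)-[R]+(K\cdot\nabla_p)[A].
\end{equation}

\emph{Step 2: the basic bound.} Since $|V^x|\le|p^*-p|\le\eps|w|+|[A]|$, we have
\begin{equation}\label{eq:Vbound}
|V^x|\big(1+|\nabla_xA(t,x^*,p)|\big)+|V^p|\le\eps H_\eps,
\end{equation}
where
\[
H_\eps=\Big(|w|+\frac{|[A]|}\eps\Big)\big(1+|B(t,x^*)|+|\nabla_xA(t,x^*,p)|\big)+\frac{|[R]|}\eps+|K|\frac{|[\nabla_pA]|}\eps .
\]
Let $\nu$ be the finite measure $\chi_\Sigma\,dt\,dz\otimes\sG\,dy\,dw$. We claim that
\begin{equation}\label{eq:claim}
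\widetilde H_\eps:=(1+|y|+|w|)H_\eps\quad\text{converges in $L^1(\nu)$ as $\eps\downarrow0$.}
\end{equation}
Indeed, $[a]/\eps=\int_0^1(y\cdot\nabla_x)a(t,x+s\eps y,p)\,ds$. For fixed $(y,w)$, Proposition~\ref{prop:decomposition} and the continuity of translations show that $[A]/\eps$, $[\nabla_pA]/\eps$, $B(t,x^*)$ and $\nabla_xA(t,x^*,p)$ converge in $L^2(\Sigma)$, and that $[R]/\eps$ converges in $L^1(\Sigma)$. The corresponding norms are at most $C(1+|y|)$ for all $\eps$, because the bounds in Proposition~\ref{prop:decomposition} are global in $x$. Since $K\in L^2(\Sigma)$, the Cauchy--Schwarz inequality and dominated convergence in $(y,w)$ prove \eqref{eq:claim}.

\emph{Step 3: the commutator.} We insert \eqref{eq:Tpsi} in \eqref{eq:weak} and average in $(y,w)$, which Step 2 allows. This gives
\begin{equation}\label{eq:averaged}
\iint(u_\eps\cT\vphi+\vphi\,J_\eps g)\,dz\,dt+\int\vphi(0,\cdot)\,J^0_\eps u_0\,dz+\int u(t,z)\,\nabla_z\vphi(t,z^*)\cdot V\,d\nu=0 .
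\end{equation}
In the last term we fix $(t,z)$ and use $z^*$ as the variable of integration. By \eqref{eq:V}, $V^x$ does not depend on $x^*$, while for a.e.\ $x^*$ the field $V^p$ is smooth and divergence free in $p^*$. Moreover $k_\eps(t,\cdot,z)\in W^{1,1}(\R^6)$, with
\begin{equation}\label{eq:gradk}
\nabla_{p^*}k_\eps=-\frac w\eps\,k_\eps,\qquad \nabla_{x^*}k_\eps=-\frac{y-\nabla_xA(t,x^*,p)^{\mathsf T}w}\eps\,k_\eps .
\end{equation}
Integrating by parts, we find $\int\nabla_z\vphi\cdot V\,k_\eps\,dz^*=\int\vphi\,h_\eps k_\eps\,dz^*$, where
\begin{equation}\label{eq:h}
h_\eps=\frac1\eps\Big(y\cdot V^x+w\cdot\big(V^p-(V^x\cdot\nabla_x)A(t,x^*,p)\big)\Big).
\end{equation}
Thus \eqref{eq:averaged} is the weak form of \eqref{eq:regularized}, with
\[
\Com_\eps(t,z^*)=\int u(t,z)\,h_\eps\,k_\eps(t,z^*,z)\,dz .
\]

\emph{Step 4: weak convergence.} By \eqref{eq:Vbound}, $|h_\eps|\le\widetilde H_\eps$. Hence, for every $\Lambda>0$,
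\[
|\Com_\eps|\le\|u\|_\infty\big(\Lambda\,J_\eps\chi_\Sigma+r_{\eps,\Lambda}\big),\qquad\text{with}\quad\|r_{\eps,\Lambda}\|_{L^1}\le\int_{\{\widetilde H_\eps>\Lambda\}}\widetilde H_\eps\,d\nu .
\]
Let $\eps$ run through a sequence tending to $0$. The functions $J_\eps\chi_\Sigma$ converge in $L^1$ by Lemma~\ref{lem:approx}. By \eqref{eq:claim}, the last integral tends to $0$ as $\Lambda\to\infty$, uniformly along the sequence. So $(\Com_\eps)$ is weakly relatively compact in $L^1$. On the other hand, $\iint\vphi\,\Com_\eps$ is the last term of \eqref{eq:averaged}, and by \eqref{eq:Vbound}
\[
\Big|\iint\vphi\,\Com_\eps\,dz\,dt\Big|\le\eps\|u\|_\infty\|\nabla\vphi\|_\infty\int H_\eps\,d\nu\longrightarrow0 .
\]
Therefore $\Com_\eps\rightharpoonup0$ in $L^1$.

\emph{Step 5: regularity.} By \eqref{eq:gradk},
\[
\iint|\nabla_zu_\eps|+|F||\nabla_pu_\eps|\,dz\,dt\le\frac{C\|u\|_\infty}\eps\int(|y|+|w|)\big(1+|\nabla_xA(t,x^*,p)|+|F(t,x^*)|\big)\,d\nu<\infty .
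\]
Equation \eqref{eq:regularized} then gives $\partial_tu_\eps\in L^1$.
\end{proof}

\begin{remark}[The deformation]{\rm
As $\eps\downarrow0$, the function $h_\eps$ in \eqref{eq:h} converges to a quadratic form in $(y,w)$. Comparison with \eqref{eq:formal} shows that this form is $-1/2$ times the Lie derivative of $|dx|^2+|dp-\nabla_xA\,dx|^2$ along $\cT$, evaluated on the vector with $dx=y$ and $\vartheta=w$. So \eqref{eq:claim} takes the place of the bound on the deformation assumed in \cite[Section~5]{AT}.\fr}
\end{remark}

\subsection{Proof of Theorem~\ref{thm:chain}}\label{sec:proof}

If $\chi\in C_c^\infty(I\times\R^6)$, then $\chi u$ solves $\cT(\chi u)=\chi g+u\,\cT\chi\in L^1$ with datum $\chi(0,\cdot)u_0$. Since the statement is local, we may therefore work under the assumptions of Lemma~\ref{lem:commutator}. Since $u$ is bounded, we may also assume that $\beta$ and $\beta'$ are bounded.

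By Lemma~\ref{lem:commutator}, $u_\eps$ is a $W^{1,1}$ function with trace $J^0_\eps u_0$ at $t=0$, and \eqref{eq:regularized} holds almost everywhere. The chain rule for Sobolev functions shows that $\beta(u_\eps)$ is a weak solution to
\[
\cT\beta(u_\eps)=\beta'(u_\eps)\,(J_\eps g+\Com_\eps)
\]
with datum $\beta(J_\eps^0u_0)$. Let $\eps\downarrow0$. By Lemma~\ref{lem:approx}, $u_\eps\to u$, $J_\eps g\to g$ and $J^0_\eps u_0\to u_0$ in $L^1$. Hence $\beta(u_\eps)\to\beta(u)$ in $L^2_\loc$, which is enough to pass to the limit in the left hand side. By Lemma~\ref{lem:product}, the right hand side converges weakly in $L^1$ to $\beta'(u)g$.\qed

\begin{corollary}[Strong continuity]\label{cor:continuity}
Under the assumptions of Theorem~\ref{thm:chain}, $t\mapsto u_t$ is continuous from $I$ to $L^2_\loc(\R^6)$.
\end{corollary}

\begin{proof}
Apply the theorem with $\beta(s)=s^2$ on $[t_0,T)$. It shows that the weakly$^*$ continuous representative of $u^2$ equals $u_{t_0}^2$ at time $t_0$, for every $t_0\in I$. Thus both $u_t$ and $u_t^2$ are weakly$^*$ continuous in $t$, and the claim follows.
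\end{proof}

\section{Regular Lagrangian flows}\label{sec:flows}

Throughout this section $F$ is admissible. We denote by $\cL$ the class of bounded nonnegative weak solutions to $\cT u=0$ such that $\sup_{t\in I}\int\jp p\,u_t\,dz<\infty$. An \emph{integral curve} is an absolutely continuous $\gamma:[0,T]\to\R^6$ with $\dot\gamma(t)=\bb(t,\gamma(t))$ for a.e.\ $t$. We write $e_t(\gamma)=\gamma(t)$.

\begin{definition}[Regular flows]
Let $\Omega\subset\R^6$ be a Borel set. A Borel map $Z:[0,T]\times\Omega\to\R^6$ is a regular flow from $\Omega$ if:
\begin{itemize}
\item[(i)] for a.e.\ $z\in\Omega$, $Z(\cdot,z)$ is an integral curve starting at $z$;
\item[(ii)] $Z(t,\cdot)_\#(\chi_\Omega\Leb)\le C\Leb$ for some constant $C$ and all $t\in I$.
\end{itemize}
\end{definition}

By (ii), this notion does not depend on the Borel representative of $F$.

\begin{theorem}[Existence and uniqueness of the flow]\label{thm:flow}
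Let $u\in\cL$. There is a regular flow $Z$ from $\{u_0>0\}$, unique up to a negligible set of starting points. For every $t\in I$ and every Borel $\beta:[0,\infty)\to[0,\infty]$ with $\beta(0)=0$,
\begin{equation}\label{eq:transport}
Z(t,\cdot)_\#\big(\beta(u_0)\Leb\big)=\beta(u_t)\Leb .
\end{equation}
\end{theorem}

The proof uses two lemmas.

\begin{lemma}[Uniqueness in $\cL$]\label{lem:uniqueness}
Every $u\in\cL$ has constant mass and satisfies
\begin{equation}\label{eq:growth}
\int_0^T\!\!\int\frac{|\bb|}{1+|z|}\,u\,dz\,dt<\infty .
\end{equation}
Two elements of $\cL$ with the same datum coincide.
\end{lemma}

\begin{proof}
Let $e=\int\jp p\,u\,dp$. For every $r>0$ we have $\int u\jp p^{-1}dp\le2\pi\|u\|_\infty r^2+e\,r^{-2}$. Optimizing in $r$ gives $\int u\jp p^{-1}dp\le C\|u\|_\infty^{1/2}e^{1/2}$, and the right hand side is bounded in $L^2(\R^3)$ uniformly in time. Since $|\bb|\le1+2|F|$, this proves \eqref{eq:growth}. Testing the equation with cut-off functions $\chi(z/n)$ and using \eqref{eq:growth}, we find that the mass is constant.

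If $u,u'\in\cL$ have the same datum, then $(u-u')^2\le C(u+u')$. By Theorem~\ref{thm:chain}, $(u-u')^2$ belongs to $\cL$ and has datum $0$. Its mass is therefore zero.
\end{proof}

The next statement is the no-splitting criterion of \cite{Ambrosio} and \cite[Section~8]{AT}. We include a short proof for the class $\cL$.

\begin{lemma}[No splitting]\label{lem:nosplit}
Let $\eeta$ be a finite measure on $C([0,T];\R^6)$, concentrated on integral curves, such that $(e_t)_\#\eeta=u_t\Leb$ for all $t\in I$, with $u\in\cL$. Then the conditional measures $\eeta_z$ of $\eeta$ with respect to $e_0$ are Dirac masses for $u_0\Leb$-a.e.\ $z$.
\end{lemma}

\begin{proof}
The marginals of any measure $0\le\eeta'\le\eeta$ solve the equation and are dominated by $u$, so their densities form an element of $\cL$. Fix $t\in I$ and a Borel set $U\subset\R^6$, and let $\theta(z)=\eeta_z(\{e_t\in U\})$. The measures $\chi_{\{e_t\in U\}}\eeta$ and $(\theta\circ e_0)\eeta$ have the same marginal at time $0$. By Lemma~\ref{lem:uniqueness} they have the same marginal at time $t$. Evaluating it on $\R^6\setminus U$ gives $\int\theta(1-\theta)u_0\,dz=0$. We conclude by letting $t$ vary among the rationals and $U$ in a countable base of open sets.
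\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We use the superposition principle in the form of \cite[Theorem~3.4]{AC}: a narrowly continuous, nonnegative solution of finite mass to the continuity equation, which satisfies \eqref{eq:growth}, is the family of time marginals of a finite measure $\eeta$ concentrated on integral curves. It applies to $u$ by Lemma~\ref{lem:uniqueness}. By Lemma~\ref{lem:nosplit}, $\eeta_z=\delta_{Z(\cdot,z)}$ for a Borel map $Z$, and $Z(t,\cdot)_\#(u_0\Leb)=u_t\Leb$.

Let $\beta\in C_c^1((0,\infty))$ be nonnegative, so that $\beta(s)\le Cs$. The left hand side of \eqref{eq:transport} defines an element of $\cL$ with datum $\beta(u_0)$. So does the right hand side, by Theorem~\ref{thm:chain} and Corollary~\ref{cor:continuity}. By Lemma~\ref{lem:uniqueness}, \eqref{eq:transport} holds for such $\beta$. This means that the measures
\begin{equation}\label{eq:joint}
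(Z(t,\cdot),u_0)_\#\big(\chi_{\{u_0>0\}}\Leb\big)\qquad\text{and}\qquad(\mathrm{id},u_t)_\#\big(\chi_{\{u_t>0\}}\Leb\big)
\end{equation}
on $\R^6\times(0,\infty)$ coincide. Hence \eqref{eq:transport} holds for all $\beta$. The choice $\beta=\chi_{(0,\infty)}$ shows that $Z$ is a regular flow, with $C=1$.

Let $Z'$ be another regular flow from $\{u_0>0\}$, and set $\Omega_n=\{u_0>1/n,\ \max_t|Z'(t,\cdot)|\le n\}$. The marginals of $\int_{\Omega_n}(\delta_{Z(\cdot,z)}+\delta_{Z'(\cdot,z)})\,dz$ belong to $\cL$: the first part is dominated by $nu$, and the second is bounded with bounded support. By Lemma~\ref{lem:nosplit}, $Z(\cdot,z)=Z'(\cdot,z)$ for a.e.\ $z\in\Omega_n$. The sets $\Omega_n$ cover almost all of $\{u_0>0\}$.
\end{proof}

\section{Applications}\label{sec:applications}

We now couple the field to the particles. Assume that $f\ge0$ and $F$ satisfy \eqref{eq:maxwell}, \eqref{eq:sources} and
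\begin{equation}\label{eq:finite}
\esssup_{t\in I}\Big\{\int f\,(\jp p+\log^+f)\,dz+\int|F|^2\,dx\Big\}<\infty .
\end{equation}
Then $F$ is admissible. Indeed $|j|\le\rho$, and Jensen's inequality with respect to the probability measure $c\,e^{-\jp p}dp$ gives $\rho\log\rho\le\int f(\log f+\jp p+C)\,dp$.

\subsection{The Vlasov--Maxwell system}

A \emph{bounded finite energy weak solution} is a pair $(f,F)$ satisfying \eqref{eq:maxwell}, \eqref{eq:sources} and \eqref{eq:finite}, where $f\geq0$ is a bounded weak solution to $\cT f=0$. For bounded $f$ the term $\log^+f$ in \eqref{eq:finite} is redundant. This is the class in which solutions are constructed in \cite{Rein}. We do not assume that the solution is obtained by approximation, or that it satisfies an energy inequality.

\begin{theorem}\label{thm:VM}
Let $(f,F)$ be a bounded finite energy weak solution to the relativistic Vlasov--Maxwell system. Then:
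\begin{itemize}
\item[(a)] $\cT\beta(f)=0$, with datum $\beta(f_0)$, for every $\beta\in C^1(\R)$;
\item[(b)] there is a unique regular flow $Z=(X,P)$ from $\{f_0>0\}$ for the Lorentz equations
\[
\dot X=v(P),\qquad\dot P=E(t,X)+v(P)\times B(t,X);
\]
for every $t\in I$ it maps the Lebesgue measure on $\{f_0>0\}$ to the Lebesgue measure on $\{f_t>0\}$, and $f_t(Z(t,z))=f_0(z)$ for a.e.\ $z\in\{f_0>0\}$;
\item[(c)] $\int\beta(f_t)\,dz=\int\beta(f_0)\,dz$ for all $t\in I$ and all Borel $\beta\ge0$ with $\beta(0)=0$;
\item[(d)] $f\in C(I;L^1(\R^6))$.
\end{itemize}
Statements (b), (c), (d) also hold for unbounded $f\geq0$ satisfying \eqref{eq:maxwell}, \eqref{eq:sources} and \eqref{eq:finite}, provided that $f/(1+f)$ is a weak solution to \eqref{eq:vlasov} with datum $f_0/(1+f_0)$.
\end{theorem}

\begin{proof}
The field is admissible, so (a) is Theorem~\ref{thm:chain}. In both cases of the statement, $u=f/(1+f)$ belongs to $\cL$. Theorem~\ref{thm:flow} shows that $u_t<1$ a.e.\ for every $t$, so $f_t=u_t/(1-u_t)$ is a representative of $f$. The equality of the measures in \eqref{eq:joint} gives (b) and (c). By Corollary~\ref{cor:continuity}, $t\mapsto f_t$ is continuous for local convergence in measure. The mass is constant by (c), so Scheff\'e's lemma gives (d).
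\end{proof}

\begin{corollary}[Strong stability]
Let $(f^n,F^n)$ be bounded finite energy weak solutions, with $\|f^n\|_\infty$ and the quantity in \eqref{eq:finite} bounded uniformly in $n$, and with $f^n_0\to f_0$ in $L^1$. Then a subsequence of $(f^n)$ converges in $L^1(\R^6)$, locally uniformly in $I$, to the density of a bounded finite energy weak solution.
\end{corollary}

\begin{proof}
By the weak stability proved in \cite{DL-VM,Rein}, a subsequence converges weakly$^*$ to such a solution $(f,F)$, with datum $f_0$. The equation gives equicontinuity in time, so $f^n_{t_n}\rightharpoonup f_t$ weakly in $L^2$ whenever $t_n\to t\in I$. By Theorem~\ref{thm:VM}(c), the $L^2$ and $L^1$ norms of $f^n_{t_n}$ converge to those of $f_t$. Hence the convergence is strong in $L^2$ and, by Scheff\'e's lemma, in $L^1$.
\end{proof}

\subsection{The Vlasov--Maxwell--Boltzmann system}

Collisions $(p,q)\to(p',q')$ are described by a nonnegative measure $\sm=\sm_p(dq,dp',dq')\,dp$ on $(\R^3)^4$. We assume that:
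\begin{itemize}
\item[(C1)] $\sm$ is concentrated on $\{p+q=p'+q',\ \jp p+\jp q=\jp{p'}+\jp{q'}\}$;
\item[(C2)] $\sm$ is invariant under $(p,q,p',q')\mapsto(q,p,q',p')$ and $(p,q,p',q')\mapsto(p',q',p,q)$;
\item[(C3)] the $(p,q)$-marginal of $\sm$ is at most $\bar a\,dp\,dq$, for some constant $\bar a$.
\end{itemize}
Writing $f,f_*,f',f_*'$ for the values of $f$ at $p,q,p',q'$, we set
\[
Q(f)=Q^+(f)-Q^-(f),\qquad Q^+(f)=\int f'f'_*\,d\sm_p,\qquad Q^-(f)=\int ff_*\,d\sm_p .
\]
The relativistic Boltzmann operator corresponds to $d\sm=v_M\,\sigma\,d\omega\,dq\,dp$, where $v_M\le2$ is the M{\o}ller velocity, $\omega\in\mathbb S^2$ is the direction of scattering and $\sigma$ is the differential cross section; see \cite{CK}. It satisfies (C1) and (C2), and it satisfies (C3) if the total cross section $\int\sigma\,d\omega$ is bounded, as it is for hard spheres. The case $\sm=0$ is allowed.

\begin{definition}[Renormalized solutions]
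A pair $(f,F)$ with $f\ge0$ is a global renormalized solution with data $(f_0,F_0)$ if the following holds for every $T<\infty$. Conditions \eqref{eq:maxwell}, \eqref{eq:sources} and \eqref{eq:finite} are satisfied, $F(0)=F_0$, and $Q^\pm(f)/(1+f)\in L^1_\loc$. Moreover, for every $\beta\in C^1([0,\infty))$ with $\sup_s(1+s)|\beta'(s)|<\infty$, the function $\beta(f)$ is a weak solution to
\begin{equation}\label{eq:renormalized}
\cT\beta(f)=\beta'(f)\,Q(f)
\end{equation}
with datum $\beta(f_0)$.
\end{definition}

\begin{theorem}[Global existence]\label{thm:VMB}
Assume (C1)--(C3). Let $f_0\ge0$ and $F_0=(E_0,B_0)\in L^2(\R^3)$ satisfy
\[
\int f_0\big(\jp x+\jp p+|\log f_0|\big)\,dz<\infty,\qquad\dive E_0=\int f_0\,dp,\qquad\dive B_0=0 .
\]
Then there is a global renormalized solution with data $(f_0,F_0)$ and $f\in C([0,\infty);L^1(\R^6))$. Its mass is constant. Its energy $\int\jp pf\,dz+\frac12\int|F|^2dx$ and its entropy $\int f\log f\,dz$ never exceed their initial values.
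\end{theorem}

For $\sm=0$, Theorems~\ref{thm:VMB} and~\ref{thm:VM} give Lagrangian solutions to the Vlasov--Maxwell system with $f_0\in L\log L$, whereas \cite{DL-VM} requires $f_0\in L^2$.

We shall use velocity averaging in the following form. It is a consequence of \cite{DLM,PS}, after the change of variables $p\mapsto v(p)$.

\begin{lemma}[Velocity averaging]\label{lem:averaging}
Let $(h_n)$ be bounded in $L^\infty(I\times\R^6)$, and let $\cD h_n=\dive_pa_n+c_n$ with $(a_n)$ and $(c_n)$ bounded in $L^1_\loc$. Then, for every $\psi\in C_c^\infty(\R^3)$, the sequence $\int h_n\psi\,dp$ is relatively compact in $L^1_\loc((0,T)\times\R^3)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:VMB}]
\emph{Step 1: approximate solutions.} Set
\[
\theta_n=\frac{\chi_{\{\jp p+\jp q\le n\}}}{1+(f+f_*+f'+f'_*)/n},\qquad Q_n^+(f)=\int\theta_nf'f'_*\,d\sm_p,\qquad Q_n^-(f)=\int\theta_nff_*\,d\sm_p,
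\]
and $Q_n=Q_n^+-Q_n^-$. The integrands are globally Lipschitz functions of $(f,f_*,f',f'_*)\in[0,\infty)^4$. By (C1)--(C3), each of the four marginals of $\chi_{\{\jp p+\jp q\le n\}}\sm$ is at most $C_n\,dp$. Hence $Q_n$ is globally Lipschitz on nonnegative functions for the norm $\|f\|_\infty+\|(\jp x+\jp p)f\|_{L^1}$, and $Q_n(f)\ge-C_nf$. Since $\theta_n$ has the symmetries in (C2), $Q_n(f)$ is orthogonal to $1$ and to $\jp p$.

Let $\zeta_n$ be standard even mollifiers on $\R^3$, let $\tau_n\in(0,1/n)$, and put $f^n_0=\min\{f_0,n\}+e^{-\jp x-\jp p}/n$. We solve
\begin{equation}\label{eq:approx}
\cD f^n+K^n\cdot\nabla_pf^n=Q_n(f^n),\qquad\partial_tE^n=\curl B^n-\zeta_n*j^n,\qquad\partial_tB^n=-\curl E^n,
\end{equation}
with data $(f_0^n,F_0)$. Here $\rho^n,j^n$ are the sources of $f^n$, and $K^n$ is the Lorentz force of the delayed field $\zeta_n*F^n((t-\tau_n)^+)$.

The system is solved on successive time intervals of length $\tau_n$. On each of them $K^n$ is already known, bounded and Lipschitz in $z$, so its flow is measure preserving and moves points by a bounded amount. Picard iteration for $e^{C_nt}f^n$ along this flow gives a nonnegative solution $f^n$, and $F^n$ then solves a linear equation in $L^2$. On bounded time intervals $f^n$ is bounded above, and is bounded below by a positive multiple of $e^{-\jp x-\jp p}$. This justifies the computations that follow.

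Mass is conserved, $\partial_t\rho^n+\dive j^n=0$, and $\frac d{dt}\int\jp xf^n\le\int f^n$. Conservation of mass gives $\|F^n(t)\|_{L^2}+\|\partial_t\zeta_n*F^n(t)\|_\infty\le C_n(1+t)$, with $C_n$ independent of $\tau_n$. Therefore
\[
\Big|\frac d{dt}\Big(\int\jp pf^n\,dz+\frac12\int|F^n|^2dx\Big)\Big|=\Big|\int j^n\cdot\zeta_n*\big(E^n((t-\tau_n)^+)-E^n(t)\big)\,dx\Big|\le C_n'(1+t)\tau_n .
\]
We choose $\tau_n$ so that $C'_n\tau_n\le1/n$. Finally, by (C2),
\[
\frac d{dt}\int f^n\log f^n\,dz=-\frac14\int D^n\,dz,\qquad D^n=\int\theta_n(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\sm_p\ge0,
\]
where $f=f^n$ in the integrand. The moments control the negative part of the entropy, so for every $T$
\begin{equation}\label{eq:bounds}
\sup_{t\le T}\Big\{\int f^n(\jp x+\jp p+|\log f^n|)\,dz+\int|F^n|^2dx\Big\}+\int_0^T\!\!\int D^n\,dz\,dt\le C_T .
\end{equation}

\emph{Step 2: weak limits.} We fix $T$ and pass to subsequences freely; a diagonal argument handles all $T$ at once. By \eqref{eq:bounds}, $f^n\rightharpoonup f$ weakly in $L^1(I\times\R^6)$ and $F^n\rightharpoonup F$ weakly$^*$ in $L^\infty(0,T;L^2)$. The delayed and mollified fields have the same limit $F$. Since $\dive E^n=\dive E_0+\zeta_n*(\rho^n-\rho^n(0))$, the pair $(f,F)$ satisfies \eqref{eq:maxwell}, \eqref{eq:sources} and $F(0)=F_0$. It satisfies \eqref{eq:finite} by lower semicontinuity. In particular, $F$ is admissible.

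For $\delta\in\{1,1/2,1/3,\dots\}$ let $\pi_\delta(s)=s/(1+\delta s)$. We have $s\pi'_\delta(s)\le\pi_\delta(s)\le1/\delta$ and $0\le\pi'_\delta\le1$. By (C3), and by distinguishing whether $f'f'_*\le\lambda ff_*$ or not, we obtain for every $\lambda>1$
\begin{equation}\label{eq:arkeryd}
\pi'_\delta(f^n)Q_n^-(f^n)\le\bar a\,\rho^n\pi_\delta(f^n),\qquad Q_n^+(f^n)\le\lambda\,Q_n^-(f^n)+\frac{D^n}{\log\lambda}.
\end{equation}
Since $(\rho^n)$ is equi-integrable, the sequences $\pi'_\delta(f^n)Q_n^\pm(f^n)$ are equi-integrable on bounded sets. So we may assume that, for every $\delta$,
\[
\pi_\delta(f^n)\rightharpoonup u_\delta\quad\text{weakly$^*$ in $L^\infty$},\qquad\pi'_\delta(f^n)Q^\pm_n(f^n)\rightharpoonup W^\pm_\delta\quad\text{weakly in $L^1_\loc$}.
\]
We may also assume that $D^n$ converges weakly$^*$ to a finite measure, and we denote by $D$ the density of its absolutely continuous part. By \eqref{eq:bounds}, $\sup_n\|f^n-\pi_\delta(f^n)\|_{L^1}\to0$ as $\delta\downarrow0$. Hence $u_\delta\uparrow f$ almost everywhere.

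The functions $\pi_\delta(f^n)$ solve
\[
\cD\pi_\delta(f^n)+\dive_p\big(K^n\pi_\delta(f^n)\big)=\pi'_\delta(f^n)Q_n(f^n).
\]
By Lemma~\ref{lem:averaging}, their momentum averages converge strongly in $L^1_\loc$, and so in $L^2_\loc$ because they are bounded. Hence $K^n\pi_\delta(f^n)\to Ku_\delta$ in the sense of distributions, and $u_\delta$ is a bounded weak solution to
\begin{equation}\label{eq:udelta}
\cT u_\delta=W_\delta^+-W^-_\delta\qquad\text{with datum }\pi_\delta(f_0).
\end{equation}
Letting $\delta\downarrow0$ in the averages and using the moment bounds in \eqref{eq:bounds}, we also get
\begin{equation}\label{eq:averages}
\int f^n\psi\,dp\to\int f\psi\,dp\quad\text{for all }\psi\in C_c^\infty(\R^3),\qquad\rho^n\to\rho,\qquad\text{in }L^1(I\times\R^3).
\end{equation}
Passing to the limit in \eqref{eq:arkeryd} with $\lambda=2$ and taking absolutely continuous parts, we find
\begin{equation}\label{eq:domination}
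0\le W^-_\delta\le\bar a\,\rho\,u_\delta,\qquad0\le W_\delta^+\le2\bar a\,\rho\,u_\delta+\frac D{\log2}.
\end{equation}

\emph{Step 3: the collision terms.} We claim that
\begin{equation}\label{eq:Qweak}
\frac{Q_n^\pm(f^n)}{1+\rho^n}\rightharpoonup\frac{Q^\pm(f)}{1+\rho}\qquad\text{weakly in }L^1(I\times\R^6).
\end{equation}
Let $\Pi^n=f^n(p)f^n(q)/(1+\rho^n)$, and define $\Pi$ in the same way from $f$. The integral of $\Pi^n$ over $\{f^n(p)>M\}\cup\{|x|+|p|>M\}$ is at most the integral of $f^n$ over the same set. This tends to $0$ as $M\to\infty$, uniformly in $n$, and the same holds with $q$ in place of $p$. On the remaining set, which is bounded, $\Pi^n\le M^2$. Thus $(\Pi^n)$ is weakly relatively compact in $L^1(dt\,dx\,dp\,dq)$. Testing against products $\vphi(t,x)\psi_1(p)\psi_2(q)$ and using \eqref{eq:averages}, we see that its limit is $\Pi$.

By (C2) and (C3), $\Pi^n(p,q)\rightharpoonup\Pi(p,q)$ and $\Pi^n(p',q')\rightharpoonup\Pi(p',q')$ in $L^1(dt\,dx\,d\sm)$. For $n\ge r$, the integral of $1-\theta_n$ over $\{\jp p+\jp q\le r\}$ with respect to $dt\,dx\,d\sm$ is at most $C_r/n$. Hence $\theta_n\to1$ locally in measure. Lemma~\ref{lem:product} and integration with respect to $\sm_p$ now give \eqref{eq:Qweak}.

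By Lemma~\ref{lem:product}, \eqref{eq:averages} and \eqref{eq:Qweak}, the function $(Q^\pm(f)-W^\pm_\delta)/(1+\rho)$ is the weak limit in $L^1_\loc$ of
\[
\big(1-\pi'_\delta(f^n)\big)\,\frac{Q^\pm_n(f^n)}{1+\rho^n}.
\]
We have $0\le1-\pi'_\delta(f^n)\le2\delta M+\chi_{\{f^n>M\}}$ for every $M$. Since the sequences in \eqref{eq:Qweak} are equi-integrable, the $L^1$ norm of the displayed expression tends to $0$ as $\delta\downarrow0$, uniformly in $n$. As $W^\pm_\delta$ is monotone in $\delta$, we conclude that
\begin{equation}\label{eq:Wlimit}
W^\pm_\delta\uparrow Q^\pm(f)\qquad\text{a.e., as }\delta\downarrow0 .
\end{equation}

\emph{Step 4: renormalization of the limit.} Let $\beta\in C^1([0,\infty))$ satisfy $|\beta'(s)|\le C/(1+s)$. Since $F$ is admissible, Theorem~\ref{thm:chain} applies to \eqref{eq:udelta} and gives
\[
\cT\beta(u_\delta)=\beta'(u_\delta)\,(W^+_\delta-W_\delta^-)\qquad\text{with datum }\beta(\pi_\delta(f_0)).
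\]
By \eqref{eq:domination}, $|\beta'(u_\delta)|W^\pm_\delta\le C'(\rho+D)$, which is locally integrable. Also $|\beta(u_\delta)|\le C'(1+\log(1+f))\in L^2_\loc$. Dominated convergence and \eqref{eq:Wlimit} give \eqref{eq:renormalized}. The same bound shows that $Q^\pm(f)/(1+f)\le C'(\rho+D)$. Thus $(f,F)$ is a renormalized solution.

The mass, energy and entropy of $f^n_0$ converge to those of $f_0$. By lower semicontinuity, the statements on these quantities, and the bound on $\int f(\jp x+\jp p+|\log f|)$ inherited from \eqref{eq:bounds}, hold for a.e.\ $t$. By Corollary~\ref{cor:continuity}, $f/(1+f)$ is continuous in time with values in $L^2_\loc(\R^6)$. Fatou's lemma extends the bound to every $t$, and Vitali's theorem gives $f\in C([0,\infty);L^1(\R^6))$. A last application of lower semicontinuity gives the statements on mass, energy and entropy for every $t$.
\end{proof}

\end{document}
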